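\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3cm, bottom=3cm, left=3.2cm, right=3.2cm]{geometry}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{rmk*}{Remark}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bR{{\mathbb R}}
\newcommand\Qlb{\bar{\mathbb Q}_\ell}
\newcommand\CO{{\mathcal O}}
\newcommand\fg{{\mathfrak g}}
\newcommand\ad{\mathbf{A}}
\newcommand\hG{G^\vee}
\newcommand\al{\alpha}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[The optimal Ramanujan bound for exceptional groups]{On the optimal Ramanujan bound for cusp forms on exceptional groups over function fields}
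\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simple group of exceptional type over a global function field of good characteristic, and let $\pi$ be an arbitrary cuspidal automorphic representation of $G$. We prove that the nilpotent orbit of the Arthur $SL(2)$ of $\pi$ lies in the closure of $G_2(a_1)$, $F_4(a_3)$, $D_4(a_1)$, $A_4+A_2$ or $E_8(b_6)$, according as $G$ has type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. In the first three types this orbit is attained. The eigenvalues of the Satake parameters of $\pi$ in the adjoint representation are consequently bounded by $q_w^2$, $q_w^3$, $q_w^3$, $q_w^4$ and $q_w^8$. We show that the first four exponents are optimal, and that the optimal exponent for $E_8$ is at least $5$.

The upper bound comes from an extremal argument, which attaches to every cusp form a Fourier coefficient with anisotropic stabilizer. The extremal cusp forms live on the projective line, and their Hecke eigenvalues are found by specializing $q$ to roots of unity.
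\end{abstract}

\maketitle

\section{Introduction}

Cusp forms on groups other than $GL(n)$ need not be tempered \cite{HPS}. The generalized Ramanujan problem therefore has two parts \cite{Sa}. The first is to find conditions that guarantee temperedness. The second is to determine how far from tempered an arbitrary cusp form can be.

Over function fields the first part is now well understood at the unramified places. Ciubotaru and Harris \cite{CH,CH2} combined V.~Lafforgue's parametrization \cite{Laf18} with the theory of weights and the classification of the spherical unitary dual. They proved temperedness at the unramified places when one unramified component is generic and one component is tempered. The second hypothesis was removed for split adjoint groups in \cite{OAI}, as a consequence of the following form of Arthur's conjectures \cite{A}. An independent proof for everywhere unramified forms is due to Gaitsgory, Lafforgue and Raskin \cite{GLR}.

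\begin{thm*}[{\cite[Theorem 1.1]{OAI}}]
Let $\pi$ be a cuspidal automorphic representation of a split semisimple group $G$ over a function field. There is a nilpotent orbit $\CO_\pi$ in the Lie algebra of the dual group, with neutral element $h$, such that the real part of the Satake parameter of $\pi$ at every unramified place $w$ is $q_w^{h/2}$.
\end{thm*}

This turns the second part of the problem into the question of how large $\CO_\pi$ can be. Unitarity says little about it. For instance, the spherical representation attached to the subregular orbit is unitary, and in types $F_4$, $E_6$, $E_7$, $E_8$ its Satake parameter has the eigenvalue $q^7$, $q^8$, $q^{13}$, $q^{23}$ in the adjoint representation. A better bound has to use cuspidality.

For classical groups over number fields, bounds of this kind follow from the work of J.-S.~Li \cite{Li}, and were sharpened for symplectic groups by Jiang and Liu \cite{JL}. Non-tempered cusp forms on $G_2$ over number fields are well known \cite{GGJ}. For the larger exceptional groups, certain very small representations are known not to be cuspidal \cite{MS,GGKPS}, but to our knowledge no optimal bound has been published. The purpose of this paper is to prove the following.

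\begin{thm*}[Theorems \ref{mainthm} and \ref{sharpthm}, below]
Let $G$ be a split simple group of exceptional type over a function field $K$ of characteristic $p\ge 5$, with $p\ge 7$ for $E_8$. Define $\CO_G$ and $\theta_G$ by
\[
\begin{array}{c|ccccc}
G & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
\CO_G & G_2(a_1) & F_4(a_3) & D_4(a_1) & A_4+A_2 & E_8(b_6)\\
\theta_G & 2&3&3&4&8
\end{array}
\]
\begin{enumerate}
\item For every cuspidal automorphic representation $\pi$ of $G$, the orbit $\CO_\pi$ lies in the closure of $\CO_G$. In particular $|\beta(s_w)|\le q_w^{\theta_G}$ for every root $\beta$ of the dual group and every Satake parameter $s_w$ of $\pi$.
\item Let $K=\bF_q(t)$ with $q$ large. In types $G_2$, $F_4$ and $E_6$ there is a cuspidal $\pi$ with $\CO_\pi=\CO_G$. In type $E_7$ there is one that attains the exponent $4$. In type $E_8$ there is one whose exponent is at least $5$.
\end{enumerate}
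\end{thm*}

There is no hypothesis on the local components or the level of $\pi$. For $F_4$ and $E_6$ the theorem gives the optimal bound for the Satake parameters in every representation of the dual group. The case of $G_2$ is easy and is included for completeness.

\begin{rmk*}
We do not settle the problem in every type. For $E_7$ we determine the optimal exponent but not the largest orbit. For $E_8$ we only show that the optimal exponent lies between $5$ and $8$. Remark \ref{limits} explains where the method stops.
\end{rmk*}

The upper bound is assembled from three elements. The first is that every cusp form has a nonzero Fourier coefficient attached to a nilpotent element whose centralizer contains no split torus. Over number fields this is a theorem of Gomez, Gourevitch and Sahi \cite{GGS}. We give a short proof that uses only root subgroups, and so applies in characteristic $p$. It maximizes the norm of a cocharacter, in the spirit of Kempf \cite{Ke}.

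The second element is arithmetic. Over a function field only groups of type $A$ can be anisotropic \cite{Ha}. Together with a computation of Tits algebras, this shows that the nilpotent element just obtained cannot be small. Hence certain degenerate principal series contain no local component of a cusp form (Theorem \ref{degthm}). This step holds over totally imaginary number fields as well, and it does not use \cite{OAI}.

The third element is combinatorial. If $\CO_\pi$ is not in the closure of $\CO_G$, the Chebotarev density theorem gives a place at which $\pi$ does lie in one of those degenerate principal series.

For the lower bound we use the cusp form on $\mathbb P^1$ attached to a cuspidal unipotent character of $G(\bF_q)$. The use of such explicit forms on $\mathbb P^1$ is familiar from \cite{HNY,GHS}. We show that one Hecke eigenvalue of this form is a quotient of two elliptic fake degrees, of the kind studied by Ciubotaru and Opdam \cite{CO}. The upper bound controls the degree of this quotient as a function of $q$. Springer's theory of regular elements \cite{Spr} gives its values at enough roots of unity to determine it.

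\section{Parameters of cuspidal representations and nilpotent orbits}\label{sec_param}

Throughout, $G$ is a split, almost simple group of exceptional type, of any isogeny type. Except where the contrary is stated, $K$ is a global function field whose characteristic $p$ is \emph{good} for $G$: this means $p\ge5$, and $p\ge 7$ for $E_8$. We write $\ad$ for the adeles of $K$, and $O_w$ and $q_w$ for the ring of integers and the order of the residue field at a place $w$. Let $\hG$ be the complex dual group and $\fg^\vee$ its Lie algebra.

Nilpotent orbits carry their Bala--Carter labels, and $\CO\le\CO'$ means that $\CO$ lies in the closure of $\CO'$. Simple roots are numbered as in Bourbaki, and weighted Dynkin diagrams are written as strings in that order. We use the standard tables of weighted diagrams, dimensions, centralizers and closure relations \cite[\S13.1, \S13.4]{Ca}. They are the same in good characteristic as in characteristic zero \cite{LS,Spa}.

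For a nilpotent orbit $\CO\subset\fg^\vee$, choose a corresponding $\mathfrak{sl}(2)$-triple. Let $h_\CO$ be its neutral element and $H_\CO$ its centralizer in $\hG$. Let $\theta(\CO)$ be half the largest eigenvalue of $\operatorname{ad}h_\CO$.

If $h_\CO$ is dominant, an element of $\CO$ has largest Jordan block of size $\lambda(h_\CO)+1$ in the representation of highest weight $\lambda$. Hence
\begin{equation}\label{monotone}
\CO\le\CO'\ \Longrightarrow\ \lambda(h_\CO)\le\lambda(h_{\CO'})\quad\text{for all dominant }\lambda .
\end{equation}

Let $\pi$ be a cuspidal automorphic representation of $G(\ad)$. We say that $\pi$ is unramified at $w$ if $\pi_w$ has a nonzero $G(O_w)$-fixed vector, and we then write $s_w\in\hG$ for its Satake parameter. Fix a prime $\ell\neq p$ and an isomorphism $\Qlb\simeq\bC$. We need two facts.

\begin{thm}[V.~Lafforgue \cite{Laf18}]\label{lafforgue}
There are a finite extension $E$ of $\mathbb Q_\ell$ and a continuous homomorphism $\sigma: Gal(K^{sep}/K)\to\hG(E)$ such that, for almost all $w$, $\sigma$ is unramified at $w$ and the semisimple part of $\sigma(Frob_w)$ is conjugate to $s_w$.
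\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{decomp}
There is a unique nilpotent orbit $\CO=\CO_\pi$ such that, at every place $w$ where $\pi$ is unramified, we have up to conjugacy
\[
s_w=c_w\,q_w^{h_\CO/2},
\]
with $c_w$ in a compact subgroup of $H_\CO$.
\end{thm}

\begin{defn}
We call $\CO_\pi$ the {\bf Arthur type} of $\pi$, and $\theta(\CO_\pi)$ the {\bf exponent} of $\pi$.
\end{defn}

Thus the maximum of $|\beta(s_w)|$ over the roots $\beta$ of $\hG$ is $q_w^{\theta(\CO_\pi)}$.

Let $L_\CO\subset\hG$ be the centralizer of a maximal torus of $H_\CO$. It is the Bala--Carter Levi subgroup of $\CO$: the chosen triple lies in its Lie algebra and is distinguished there. Roots of $L_\CO$ are taken with respect to a maximal torus whose Lie algebra contains $h_\CO$.

\begin{lemma}\label{goodplace}
Let $\CO=\CO_\pi$. There are infinitely many places $w$ at which, after conjugation, $s_w=c_w\,q_w^{h_\CO/2}$ with $c_w$ central in $L_\CO$.
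\end{lemma}

\begin{proof}
Choose a faithful representation of $\hG$ and a $\sigma$-stable lattice in it. By the Chebotarev density theorem there are infinitely many $w$ of even degree such that $\sigma(Frob_w)\equiv1$ and $q_w^{1/2}\equiv1$ modulo $\ell^2$.

For such $w$ the eigenvalues of $c_w$ lie in the torsion-free group $1+\ell^2\bar{\mathbb Z}_\ell$. The Zariski closure of the group generated by the semisimple element $c_w$ is therefore a torus. So $c_w$ lies in a maximal torus of $H_\CO$, and these tori are all conjugate in $H_\CO$.
\end{proof}

\begin{lemma}\label{degenerate}
Let $M$ be a Levi subgroup of $G$, with dual Levi subgroup $M^\vee\subset \hG$, and let $P$ be a parabolic subgroup with Levi factor $M$. Suppose that $\beta(s_w)=q_w$ for all $\beta$ in a system of simple roots of $M^\vee$. Then $\pi_w$ is a subquotient of $\Ind_{P(K_w)}^{G(K_w)}\chi$ for a character $\chi$ of $M(K_w)$.
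\end{lemma}

\begin{proof}
By hypothesis, $s_w$ is the product of a central element of $M^\vee$ and the Satake parameter of the trivial representation of $M(K_w)$. So it is the Satake parameter of an unramified character $\chi$ of $M(K_w)$. The representation unitarily induced from $\chi$ has a spherical subquotient with parameter $s_w$, and this subquotient is $\pi_w$.
\end{proof}

\section{The main theorems}\label{sec_main}

The data attached to $G$ are collected in Table \ref{t:main}. In type $E_7$ both classes of Levi subgroups of type $A_5$ are allowed. The number $d_G$ is the largest value of $2\dim G/P$, as $P$ runs over the parabolic subgroups with Levi factor of one of the listed types.

\begin{table}[h]
\caption{The extremal orbits.}\label{t:main}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$G$ & $\CO_G$ & diagram & $\theta_G=\theta(\CO_G)$ & Levi types & $d_G$\\ \hline
$G_2$ & $G_2(a_1)$ & $02$ & $2$ & $G_2$ & $0$\\
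$F_4$ & $F_4(a_3)$ & $0200$ & $3$ & $B_3,\ C_3$ & $30$\\
$E_6$ & $D_4(a_1)$ & $000200$ & $3$ & $A_4,\ D_4$ & $52$\\
$E_7$ & $A_4+A_2$ & $0002000$ & $4$ & $A_5,\ D_4$ & $102$\\
$E_8$ & $E_8(b_6)$ & $00020002$ & $8$ & $D_6,\ E_6$ & $180$\\ \hline
\end{tabular}
\end{table}

\begin{thm}\label{mainthm}
Every cuspidal automorphic representation $\pi$ of $G(\ad)$ satisfies $\CO_\pi\le\CO_G$. In particular its exponent is at most $\theta_G$.
\end{thm}

\begin{thm}\label{sharpthm}
Let $K=\bF_q(t)$, of good characteristic, with $q$ sufficiently large. There is a cuspidal automorphic representation $\pi$ of $G(\ad)$, unramified outside $0$ and $\infty$, such that:
\begin{enumerate}
\item $\CO_\pi=\CO_G$ if $G$ has type $G_2$, $F_4$ or $E_6$;
\item the exponent of $\pi$ is $4$ if $G$ has type $E_7$;
\item the exponent of $\pi$ is at least $5$ if $G$ has type $E_8$.
\end{enumerate}
\end{thm}

Theorem \ref{sharpthm} is proved in \S\ref{sec_line}. We deduce Theorem \ref{mainthm} from the next statement, which applies at ramified places too.

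\begin{thm}\label{degthm}
Let $K$ be a function field of good characteristic or a totally imaginary number field. Let $\pi$ be a cuspidal automorphic representation of $G(\ad)$, let $w$ be a finite place, and let $P$ be a parabolic subgroup whose Levi factor $M$ has one of the types in Table \ref{t:main}. Then $\pi_w$ is not a subquotient of $\Ind_{P(K_w)}^{G(K_w)}\chi$ for any character $\chi$ of $M(K_w)$.
\end{thm}

The following notion is central to the proof. Let $\fg$ be the Lie algebra of $G$.

\begin{defn}
A nilpotent element $e\in\fg(K)$ is {\bf $K$-distinguished} if its centralizer in $G$ contains no nontrivial $K$-split torus.
\end{defn}

The results on Fourier coefficients and nilpotent orbits that we quote below are proved in \S\ref{sec_fourier} and \S\ref{sec_cases}.

\begin{proof}[Proof of Theorem \ref{degthm}]
Suppose that $\pi_w$ is such a subquotient. By Proposition \ref{p:coefficient}, $\pi$ has a nonzero Fourier coefficient attached to a $K$-distinguished element $e$. By Proposition \ref{p:local}, $e$ lies in the closure of the Richardson orbit of $P$. That orbit has dimension $2\dim G/P\le d_G$.

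Proposition \ref{p:small} now leaves one possibility: $G$ has type $E_7$ and $e$ lies in the orbit $A_3+A_2+A_1$, of dimension $100$. If $M$ has type $A_5$, the Richardson orbit has dimension $96$. If $M$ has type $D_4$, the Richardson orbit is $(A_5)''$, whose closure does not contain $A_3+A_2+A_1$. Either case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Put $\CO=\CO_\pi$ and suppose that $\CO\not\le\CO_G$. By Proposition \ref{p:large}, there is a Levi subgroup $M^\vee$ of $\hG$, of one of the types in Table \ref{t:main}, whose simple roots $\beta$ are roots of $L_\CO$ and satisfy $\beta(h_\CO)=2$.

Choose $w$ as in Lemma \ref{goodplace}. Then $\beta(s_w)=q_w$ for all these $\beta$. The list of Levi types is stable under duality, so Lemma \ref{degenerate} contradicts Theorem \ref{degthm}. The bound on the exponent follows from \eqref{monotone}.
\end{proof}

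\begin{cor}\label{Lr}
Let $r_G=\frac{10}3,\ \frac{14}5,\ \frac{14}5,\ \frac83,\ \frac{58}{21}$ in types $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ respectively. The smooth matrix coefficients of every unramified local component of a cuspidal representation of $G(\ad)$ lie in $L^r(G(K_w))$ for all $r>r_G$. In types $G_2$, $F_4$ and $E_6$, no smaller number has this property for all $K$.
\end{cor}

\begin{proof}
Let $\varpi_i$ be the fundamental weights of $\hG$, and let $h_{reg}$ be the dominant neutral element of the regular orbit. Put $m=\max_i \varpi_i(h_\CO)/\varpi_i(h_{reg})$, where $\CO=\CO_\pi$. By the standard asymptotics of spherical functions, the infimum of the exponents $r$ in question is $2/(1-m)$.

For $\CO=\CO_G$, the diagrams in Table \ref{t:main} give $m=\frac25,\frac27,\frac27,\frac14,\frac8{29}$. Now apply \eqref{monotone} and Theorems \ref{mainthm} and \ref{sharpthm}.
\end{proof}

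\begin{remark}\label{limits}
The orbit $A_3+A_2+A_1$ in $E_7$ and the orbit $D_4(a_1)+A_2$ in $E_8$ do contain $K$-distinguished elements. Their connected reductive centralizers are $PGL(2)$ and $PGL(3)$, and the forms coming from division algebras occur. The Lusztig--Spaltenstein duals of these two orbits are $A_4+A_2$ and $E_8(b_6)$. So the existence of a $K$-distinguished coefficient cannot by itself improve Theorem \ref{mainthm}. We do not know whether these two Arthur types occur in the cuspidal spectrum.
\end{remark}

\section{Fourier coefficients with anisotropic stabilizer}\label{sec_fourier}

In this section $K$ is as in Theorem \ref{degthm}. We realize $\pi$ in a space of smooth cusp forms stable under $G(\ad)$. Fix a split maximal torus $T$, with root system $\Phi$, Weyl group $W$ and root subgroups $U_\al$. Give $\mathfrak a=X_*(T)\otimes\bR$ a $W$-invariant inner product.

For $S\in\mathfrak a$, let $\fg_j$ be the $j$-eigenspace of $S$ in $\fg$, and define
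\[
U_S=\langle U_\al:\al(S)\ge2\rangle,\qquad U_S^+=\langle U_\al:\al(S)>2\rangle,\qquad L_S=\langle T,\ U_\al:\al(S)=0\rangle .
\]
Let $A_S\subset T$ be the smallest subtorus with $S\in X_*(A_S)\otimes\bR$. Then $L_S$ is the centralizer of $A_S$, and $A_S$ acts on each $\fg_j$ through a single character. It follows that $U_S/U_S^+$ is a vector group on which $L_S$ acts linearly, so that it is $L_S$-equivariantly isomorphic to $\fg_2$.

In good characteristic the Killing form $\kappa$ is nondegenerate. Fix a nontrivial character $\psi$ of $\ad/K$. The characters of $U_S(\ad)$ that are trivial on $U_S(K)U_S^+(\ad)$ are then
\[
\psi_e(u)=\psi(\kappa(e,\bar u)),\qquad e\in\fg_{-2}(K),
\]
where $\bar u$ is the image of $u$ in $\fg_2(\ad)$.

For a unipotent $K$-group $N$, write $[N]=N(K)\backslash N(\ad)$. We say that the pair $(S,e)$ \emph{occurs} in $\pi$ if $\int_{[U_S]}\varphi(u)\psi_e(u)^{-1}du\ne0$ for some $\varphi\in\pi$.

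\begin{prop}\label{p:coefficient}
If $\pi$ is cuspidal, then some pair $(S,e)$ with $e$ $K$-distinguished occurs in $\pi$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of $S\in\mathfrak a$ such that $\int_{[U_S^+]}\varphi\neq0$ for some $\varphi\in\pi$. We use the following consequence of Fubini's theorem several times. If the integral over $[N']$ vanishes on $\pi$ and $N'\subset N$, then so does the integral over $[N]$ against any character trivial on $N(K)$ and $N'(\ad)$.

\emph{The set $\Omega$ is compact and nonempty.} It contains $0$. It is closed, because $U_S^+\subset U_{S'}^+$ for all $S'$ near $S$. To see that it is bounded, let $S\in\Omega$ and choose simple roots for which $S$ is dominant. If $\al(S)>2$ for a simple root $\al$, then $U_S^+$ contains the unipotent radical of a maximal parabolic subgroup. This contradicts cuspidality, so $0\le\al(S)\le2$ for all simple $\al$.

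Choose $S\in\Omega$ of maximal norm. By Fourier expansion on the compact abelian group $[U_S/U_S^+]$, some pair $(S,e)$ occurs in $\pi$.

\emph{No nontrivial $K$-cocharacter of $L_S$ fixes $e$.} Suppose that $Z$ is one. The set of $e$ for which $(S,e)$ occurs is stable under $L_S(K)$, so we may assume that $Z\in X_*(T)$. Replacing $Z$ by $-Z$ if necessary, we may also assume that $(S,Z)\ge0$. For $\varepsilon>0$, the point $S'=S+\varepsilon Z$ then has larger norm than $S$.

If $\varepsilon$ is small, $U_{S'}^+$ is generated by $U_S^+$ and the $U_\al$ with $\al(S)=2$ and $\al(Z)>0$. Since $Z$ fixes $e$, the character $\psi_e$ is trivial on all these subgroups. Hence $S'\in\Omega$, contradicting the choice of $S$. In particular $e\ne0$.

\emph{The element $e$ is $K$-distinguished.} In good characteristic the centralizer $Z_G(e)$ is smooth. The torus $A_S$ scales $e$, so it normalizes $Z_G(e)$, and $Q=Z_G(e)^\circ A_S$ is a smooth connected $K$-group. Its maximal $K$-split tori are conjugate under $Q(K)$ \cite[Theorem C.2.3]{CGP}.

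If $Z_G(e)$ contained a nontrivial split torus, a $Q(K)$-conjugate of that torus would therefore commute with $A_S$. This conjugate would lie in $L_S$ and fix $e$, which we have just excluded.
\end{proof}

\begin{prop}\label{p:local}
Suppose that $(S,e)$ occurs in $\pi$. Suppose also that, at a finite place $w$, the representation $\pi_w$ is a subquotient of $I=\Ind_{P(K_w)}^{G(K_w)}\chi$, where $\chi$ is a character of the Levi factor of $P$. Then $e$ lies in the closure of the Richardson orbit of $P$.
\end{prop}

\begin{proof}
This is the usual Bruhat argument. Write $F=K_w$. Choose a Borel subgroup $TU$ for which $S$ is dominant, so that $U_S$ is normal in $U$. We may assume that $P\supset TU$.

The global Fourier coefficient gives a nonzero $(U_S(F),\psi_e)$-equivariant functional on $\pi_w$. The functor of $(U_S(F),\psi_e)$-coinvariants is exact, so it does not vanish on $I$.

By the Bruhat decomposition, the restriction of $I$ to $U(F)$ has a finite filtration whose quotients are compactly induced from the trivial character of $U_y(F)$. Here $U_y=U\cap yPy^{-1}$ and $y\in W$. By the localization principle \cite[\S2.36, \S6]{BZ}, the coinvariants of such a quotient vanish unless $\psi_e$ is trivial on $u(U_S\cap U_y)(F)u^{-1}$ for some $u\in U(F)$. Choose $y$ and $u$ for which this holds.

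The element $u$ acts on $U_S/U_S^+$ through its projection $l\in L_S(F)$. Hence $\Ad(l^{-1})e$ is orthogonal to $\fg_\al$ for every root $\al$ of $yPy^{-1}$ with $\al(S)=2$. It therefore lies in the sum of the $\fg_{-\al}$ for which $\al$ is not a root of $yPy^{-1}$. This sum is the nilradical of the Lie algebra of $yPy^{-1}$, which is contained in the closure of the Richardson orbit.
\end{proof}

\section{Nilpotent orbits, case by case}\label{sec_cases}

\subsection{Small orbits}
Let $K$ again be as in Theorem \ref{degthm}.

\begin{prop}\label{p:small}
Let $e\in\fg(K)$ be a nilpotent element whose orbit has dimension at most $d_G$. In type $E_7$, assume that this orbit is not $A_3+A_2+A_1$. Then $e$ is not $K$-distinguished.
\end{prop}

\begin{proof}
We may assume that $G$ is simply connected and that $e\ne0$. This disposes of $G_2$. By \cite{Mc}, there is a cocharacter $\lambda$ associated to $e$ and defined over $K$, and the common centralizer $C$ of $e$ and $\lambda$ is a reductive $K$-group. We show that $C^\circ$ is isotropic.

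Let $Z$ be an absolutely almost simple factor of $C^\circ$, and let $K'$ be its field of definition, a finite separable extension of $K$. Then $C^\circ$ has a normal subgroup centrally isogenous to $\operatorname{Res}_{K'/K}Z$. So it is enough to find one factor $Z$ that is isotropic over $K'$. We use two criteria.
\begin{enumerate}
\item[(a)] \emph{If $Z$ is not of type $A$, it is isotropic.} This is \cite[\S3]{Ha} for function fields, and \cite[Chapter 6]{PR} for totally imaginary number fields.
\item[(b)] \emph{Let $Z$ have type $A_{n-1}$, and let $V$ be a representation of $G$ over $K$. Let $Y\subset V$ be the weight space of $Z$ for the highest weight of one of its standard $n$-dimensional representations, and let $Y(j)$ be the part of $Y$ of $\lambda$-weight $j$. If some $\dim Y(j)$ is prime to $n$, then $Z$ is isotropic.}
\end{enumerate}

To prove (b), recall that the simply connected cover of $Z$ is $SL_1(A)$ or $SU(A,\tau)$. Here $A$ is a central simple algebra of degree $n$ over a field $K''$, which is $K'$ in the first case and a quadratic extension of $K'$ in the second. In the second case we may take $n\ge3$.

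The $\lambda$-weight space $V(j)$ is a representation of $SL_1(A)$ defined over $K''$. By \cite{Ti}, each of its geometric composition factors with the central character of the chosen standard representation has multiplicity divisible by the index of $A$. So this index divides both $\dim Y(j)$ and $n$, and $A$ is split.

The cover of $Z$ is then $SL(n)$ or the special unitary group of a hermitian form in $n\ge3$ variables. Such a form is isotropic, because its trace form is a quadratic form in at least six variables over a global field with no real place. This proves (b).

Consider next the orbit $A_2+2A_1$ in $E_6$. Here $C$ is connected, of type $A_1+T_1$. For the standard representative of the orbit, $C$ is split, since the connected center of the Bala--Carter Levi subgroup is a maximal torus. Every other representative gives a twist of this group by a cocycle with values in $C$. Such a twist does not change the center, so $C$ contains a split torus.

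By the tables, the remaining orbits of dimension at most $d_G$ for which (a) does not apply are those in Table \ref{t:small}, together with the excluded orbit in $E_7$. We apply (b) to them, with $V$ of dimension $26$, $27$, $56$ and $248$ in the four types.

Each line of the table gives a pair of commuting subgroups $Z$ and $J$ of $G$, and the class of $e$ in the Lie algebra of $J$. We take $\lambda$ in $J$. Comparison of dimensions shows that $C^\circ=Z\cdot(C\cap J)^\circ$, so that $Z$ is a simple factor of $C^\circ$. The $J$-module $Y$ is read off from the restriction of $V$ to $Z\times J$. For example, $56=(2,12)\oplus(1,32)$ for $A_1\times D_6$, and $56=(2,26)\oplus(4,1)$ for $A_1\times F_4$. When $J$ has two factors and $Y$ is given by one number, $Y$ is a standard module of the first factor.

In every line $\dim Y(j)$ is prime to $n$, so (b) applies.
\end{proof}

\begin{table}[h]
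\caption{Small orbits whose reductive centralizer has only factors of type $A$.}\label{t:small}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$G$ & orbit & $C^\circ$ & $Z$ & $J$ & $e$ in $J$ & $Y$ & $j$ & $\dim Y(j)$\\ \hline
$F_4$ & $\tilde A_1$ & $A_3$ & $A_3$ & $\tilde A_1$ & $(2)$ & $2$ & $1$ & $1$\\
 & $A_1+\tilde A_1$ & $2A_1$ & $A_1$ & $C_3$ & $(2^3)$ & $6$ & $1$ & $3$\\
 & $A_2$ & $A_2$ & $\tilde A_2$ & $A_2$ & $(3)$ & $3$ & $2$ & $1$\\ \hline
$E_6$ & $A_1$ & $A_5$ & $A_5$ & $A_1$ & $(2)$ & $2$ & $1$ & $1$\\
 & $3A_1$ & $A_2+A_1$ & $A_1$ & $A_5$ & $(2^3)$ & $6$ & $1$ & $3$\\
 & $A_2$ & $2A_2$ & $A_2$ & $2A_2$ & $(3),(1^3)$ & $3$ & $2$ & $1$\\
 & $A_2+A_1$ & $A_2+T_1$ & $A_2$ & $2A_2$ & $(3),(2,1)$ & $3$ & $2$ & $1$\\ \hline
$E_7$ & $A_2$ & $A_5$ & $A_5$ & $A_2$ & $(3)$ & $3$ & $2$ & $1$\\
 & $A_2+A_1$ & $A_3+T_1$ & $A_3$ & $A_3+A_1$ & $(3,1),(2)$ & $4$ & $2$ & $1$\\
 & $A_2+2A_1$ & $3A_1$ & $A_1$ & $D_6$ & $(3^3,1^3)$ & $12$ & $2$ & $3$\\
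 & $2A_2+A_1$ & $2A_1$ & $A_1$ & $F_4$ & $\tilde A_2+A_1$ & $26\oplus1$ & $4$ & $1$\\
 & $(A_3+A_1)'$ & $3A_1$ & $A_1$ & $D_6$ & $(5,2^2,1^3)$ & $12$ & $4$ & $1$\\
 & $D_4(a_1)$ & $3A_1$ & $A_1$ & $D_6$ & $(5,3,1^4)$ & $12$ & $4$ & $1$\\
 & $A_3+2A_1$ & $2A_1$ & $A_1$ & $D_6$ & $(4^2,3,1)$ & $12$ & $2$ & $1$\\
 & $D_4(a_1)+A_1$ & $2A_1$ & $A_1$ & $D_6$ & $(5,3,2^2)$ & $12$ & $4$ & $1$\\
 & $A_3+A_2$ & $A_1+T_1$ & $A_1$ & $D_6$ & $(5,3^2,1)$ & $12$ & $4$ & $1$\\
 & $A_4$ & $A_2+T_1$ & $A_2$ & $A_5$ & $(5,1)$ & $6$ & $4$ & $1$\\ \hline
$E_8$ & $A_2+A_1$ & $A_5$ & $A_5$ & $A_2+A_1$ & $(3),(2)$ & $3\otimes2$ & $3$ & $1$\\
 & $D_4(a_1)+A_1$ & $3A_1$ & $A_1$ & $E_7$ & $D_4(a_1)+A_1$ & $56$ & $5$ & $1$\\
 & $A_4$ & $A_4$ & $A_4$ & $A_4$ & $(5)$ & $\wedge^2 5$ & $6$ & $1$\\ \hline
\end{tabular}
\end{table}

\subsection{Large orbits}
We now turn to the dual group.

\begin{prop}\label{p:large}
Let $\CO\subset\fg^\vee$ be a nilpotent orbit with $\CO\not\le\CO_G$. Then the roots $\beta$ of $L_\CO$ with $\beta(h_\CO)=2$ include a system of simple roots of a Levi subgroup of $\hG$ of one of the types in Table \ref{t:main}.
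\end{prop}

\begin{proof}
By the closure diagrams, the orbits $\CO\not\le\CO_G$ are the following.
\begin{itemize}
\item In $G_2$: the regular orbit.
\item In $F_4$: the orbits $B_3$, $C_3$, $F_4(a_2)$, $F_4(a_1)$ and $F_4$.
\item In $E_6$: those whose label has a component other than $A_1$, $A_2$, $A_3$, $D_4(a_1)$.
\item In $E_7$: those whose label has a component other than $A_1,\dots,A_4$, $D_4(a_1)$.
\item In $E_8$: those whose label has a component $D_6$, $D_7$, $D_7(a_1)$, $E_6$, $E_7$, $E_7(a_1)$, $E_7(a_2)$ or $E_7(a_3)$, and the distinguished orbits other than $E_8(b_6)$ and $E_8(a_7)$.
\end{itemize}
We find the required roots in the simple factor of $L_\CO$ that corresponds to the component in question. If that component is regular, a subset of the simple roots will do.

In the other cases we exhibit roots with Dynkin diagram $B_3$ or $C_3$ in type $F_4$, and $D_4$, $D_6$ or $E_6$ in type $E$. This suffices. Indeed, the roots of $\hG$ in their span form a Levi subsystem of the same rank that contains the given system, and for these types the two must coincide.

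A component $D_n(a_k)$ has partition $(2a+1,2k+1)$ with $a=n-k-1$. The coordinates of its neutral element include $2a,2a-2,\dots,2,0$. On these coordinates we obtain the simple roots of a system $D_{a+1}$, all with value $2$. We have $a\ge3$ except for $D_4(a_1)$, and $a=5$ for $D_7(a_1)$, as required.

For $F_4(a_1)$, with diagram $2202$, the roots $\al_1,\ \al_2,\ \al_3+\al_4$ have type $B_3$. For $F_4(a_2)$, with diagram $0202$, the roots $\al_2+\al_3,\ \al_4,\ \al_1+\al_2+2\al_3$ have type $C_3$.

The components of type $E$ are treated in Table \ref{t:large}. In its last two columns a string such as $245$ stands for the root $\al_2+\al_4+\al_5$. We give the branch node, and then the three arms, each read outwards. The upper part of the table is used for $G$ of type $E_6$ or $E_7$, and the lower part for $E_8$.
\end{proof}

\begin{table}[h]
\caption{Subsystems whose simple roots have value $2$.}\label{t:large}
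\begin{tabular}{|c|c|c|c|l|}
\hline
component & diagram & type & branch & arms\\ \hline
$E_6(a_1),\ E_7(a_1),\ E_7(a_2)$ & $22202\dots$ & $D_4$ & $34$ & $1\mid 2\mid 5$\\
$E_6(a_3),\ E_7(a_3)$ & $200202\dots$ & $D_4$ & $4$ & $13\mid 2345\mid 56$\\
$E_7(a_4)$ & $2002002$ & $D_4$ & $4$ & $13\mid 2345\mid 567$\\
$E_7(a_5)$ & $0002002$ & $D_4$ & $4$ & $123456\mid 2345\mid 567$\\ \hline
$E_7(a_1),\ E_8(a_1)$ & $2220222\dots$ & $D_6$ & $34$ & $1\mid 2\mid 5,\ 6,\ 7$\\
$E_7(a_2),\ E_8(a_2)$ & $2220202\dots$ & $E_6$ & $34$ & $1\mid 2,\ 456\mid 5,\ 67$\\
$E_7(a_3),\ E_8(a_3)$ & $2002022\dots$ & $D_6$ & $56$ & $7\mid 234\mid 4,\ 13,\ 245$\\
$E_8(a_4)$ & $20020202$ & $D_6$ & $56$ & $78\mid 234\mid 4,\ 13,\ 245$\\
$E_8(b_4)$ & $20020022$ & $D_6$ & $567$ & $8\mid 234\mid 4,\ 13,\ 245$\\
$E_8(a_5)$ & $20020020$ & $D_6$ & $4$ & $567\mid 2345\mid 13,\ 2456,\ 78$\\
$E_8(b_5)$ & $00020022$ & $D_6$ & $567$ & $8\mid 234\mid 4,\ 12345,\ 3456$\\
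$E_8(a_6)$ & $00020020$ & $D_6$ & $4$ & $567\mid 123456\mid 2345,\ 678,\ 1345$\\ \hline
\end{tabular}
\end{table}

\section{Cusp forms on the projective line}\label{sec_line}

In this section $K=\bF_q(t)$, of good characteristic, and $O=\prod_wO_w$. Let $\chi$ be a cuspidal unipotent character of $G(\bF_q)$. Define a function $\varphi$ on $G(\ad)$, supported on $G(K)G(O)$, by
\[
\varphi(\delta k)=\chi(\bar k_0^{-1}\bar k_\infty),\qquad \delta\in G(K),\ k\in G(O),
\]
where the bars denote reduction at $0$ and $\infty$. This is well defined, since $G(K)\cap G(O)=G(\bF_q)$.

Under $G(O_0)$, the function $\varphi$ generates a cuspidal representation of $G(\bF_q)$. The representation of $G(K_0)$ that it generates therefore has vanishing Jacquet modules. Hence $\varphi$ is a cusp form.

\subsection{A Hecke eigenvalue}
Let $\gamma$ be the highest root of $G$, and let $V$ now denote the representation of $\hG$ with highest weight $\gamma^\vee$. Its dimension is $7$, $26$, $78$, $133$, $248$ in the five types. Let $\mathcal C$ be the class of long root elements of $G$. It has dimension $2a$, where $a=\langle\rho,\gamma^\vee\rangle$ and $\rho$ is half the sum of the positive roots.

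Let $\eta$ be the Springer character of $W$ attached to $\mathcal C$, normalized so that the identity class corresponds to the sign character $\epsilon$. For $y\in W$, let $T_y$ be the corresponding maximal torus, and let $m(y)$ be the multiplicity of $\chi$ in the Deligne--Lusztig character $R_{T_y}(1)$.

In Lusztig's parametrization of the unipotent characters \cite{Lu84}, the integers $m(y)$ do not depend on $q$. Since $\chi$ is cuspidal, $m(y)=0$ unless $y$ is elliptic, that is, has no eigenvalue $1$ on $\mathfrak a$. Define the rational function
\begin{equation}\label{defF}
F(X)=\Big(\sum_{y\in W}\frac{\eta(y)\,m(y)}{\det(X-y)}\Big)\Big/\Big(\sum_{y\in W}\frac{\epsilon(y)\,m(y)}{\det(X-y)}\Big).
\end{equation}

\begin{prop}\label{p:eigen}
There is a cuspidal automorphic representation $\pi$, unramified outside $0$ and $\infty$, whose Satake parameter at the place $t=1$ satisfies $\tr(s_1\mid V)=F(q)$.
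\end{prop}

\begin{proof}
Put $z=t-1$. Let $f$ be the trace function of the intersection complex of the Schubert variety $\overline{\mathrm{Gr}}{}^{\gamma^\vee}$ in the affine Grassmannian at $z=0$, normalized to be $1$ on the open orbit. The Satake transform of $f$ is $q^{a}\tr(\,\cdot\mid V)$ \cite{Lu83}. Let $\mathsf T$ be the corresponding Hecke operator. It suffices to show that $\mathsf T\varphi=q^aF(q)\varphi$, since we may then take for $\pi$ an irreducible summand of the representation generated by $\varphi$.

We regard $\varphi$ and $\mathsf T\varphi$ as functions on $G$-bundles over $\mathbb P^1$ with trivializations at $0$ and $\infty$. A nontrivial bundle comes from a cocharacter $\mu\ne0$. For each root $\al$ with $\al(\mu)>0$, the line bundle of degree $\al(\mu)$ has sections that vanish at $\infty$ and take any value at $0$. So automorphisms of the bundle realize the whole unipotent radical of a proper parabolic subgroup at $0$, while acting trivially at $\infty$. Since $\mathsf T\varphi$ generates a cuspidal representation of $G(\bF_q)$ at $0$, it vanishes on all nontrivial bundles.

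It remains to evaluate $\mathsf T\varphi$ at $k=(k_0,k_\infty)\in G(O_0)\times G(O_\infty)$. The points of the affine Grassmannian that give the trivial bundle are uniquely represented by the elements $g\in G(\bF_q[z^{-1}])$ with $g|_{t=\infty}=1$. Translating on the left by $g^{-1}\in G(K)$, we see that the term of $g$ in $\mathsf T\varphi(k)$ is
\[
f(g)\,\chi(\bar k_0^{-1}\cdot g|_{t=0}\cdot\bar k_\infty).
\]

Write $x_{\pm\gamma}$ for the root homomorphisms. The Schubert variety consists of the base point and the $G$-translates of the affine line of points $x_\gamma(cz)z^{\gamma^\vee}$. The point $c=0$ gives a nontrivial bundle. For $c\ne0$, a computation in $SL(2)$ shows that the point is represented by $g=x_{-\gamma}(1/cz)$. Hence $g\mapsto g|_{t=0}$ maps the relevant $g$ bijectively onto $\bar{\mathcal C}=\mathcal C\cup\{1\}$.

Up to universal homeomorphism, both sides of this bijection are the affine cone over the variety of long root subgroups. So $f$ corresponds to the trace function of the intersection complex of $\bar{\mathcal C}$, which we also call $f$. As $f$ is a class function, Schur's lemma gives
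\begin{equation}\label{central}
\mathsf T\varphi=\Big(\chi(1)^{-1}\sum_{u}f(u)\chi(u)\Big)\varphi .
\end{equation}

Let $N$ be the number of positive roots. Let $Q_y$ be the Green function of $T_y$, extended by zero to $G(\bF_q)$. The Springer correspondence gives \cite{Sho}
\[
\frac1{|W|}\sum_y\eta(y)Q_y=q^{N-a}f,\qquad \frac1{|W|}\sum_y\epsilon(y)Q_y=q^{N}\mathbf 1_{\{1\}} .
\]
The function $Q_y$ is the average of the $R_{T_y}(\vartheta)$ over all characters $\vartheta$ of $T_y(\bF_q)$, a group of order $\det(q-y)$. The unipotent character $\chi$ occurs only for $\vartheta=1$. Thus $\sum_uQ_y(u)\chi(u)=|G(\bF_q)|\,m(y)/\det(q-y)$, and we obtain
\begin{equation}\label{degree}
\sum_uf(u)\chi(u)=\frac{q^a|G(\bF_q)|}{q^N|W|}\sum_y\frac{\eta(y)m(y)}{\det(q-y)},\qquad
\chi(1)=\frac{|G(\bF_q)|}{q^N|W|}\sum_y\frac{\epsilon(y)m(y)}{\det(q-y)} .
\end{equation}
Together with \eqref{central}, this proves the proposition.
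\end{proof}

\subsection{Specialization to roots of unity}
We now choose $\chi$. The names and degrees below are those of \cite[\S13.9]{Ca}, and $\Phi_d$ is the $d$-th cyclotomic polynomial evaluated at $q$.
\[
\begin{array}{ll}
G_2[1] & \frac16\,q\,\Phi_1^2\Phi_6\\[2pt]
F_4^{II}[1] & \frac1{24}\,q^4\,\Phi_1^4\Phi_6^2\Phi_8\Phi_{12}\\[2pt]
E_6[\theta] & \frac13\,q^7\,\Phi_1^6\Phi_2^4\Phi_4^2\Phi_5\Phi_8\\[2pt]
E_7[\xi] & \frac12\,q^{11}\,\Phi_1^7\Phi_3^3\Phi_4^2\Phi_5\Phi_7\Phi_8\Phi_9\Phi_{12}\\[2pt]
E_8[\zeta] & \frac15\,q^{16}\,\Phi_1^8\Phi_2^8\Phi_3^4\Phi_4^4\Phi_6^4\Phi_7\Phi_8^2\Phi_9\Phi_{12}^2\Phi_{14}\Phi_{18}\Phi_{24}
\end{array}
\]

\begin{prop}\label{p:values}
Put $x_k=X^k+X^{-k}$. For these characters, the function $F$ is given by Table \ref{t:F}.
\end{prop}

\begin{table}[h]
\caption{The Hecke eigenvalues.}\label{t:F}
\begin{tabular}{|c|c|c|c|c|}
\hline
$G$ & $F(X)$ & $b$ & $d$ & $(\epsilon\eta)(y_d)$\\ \hline
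$G_2$ & $2x_1+3$ & $1$ & $2,\ 3$ & $-1,\ 1$\\
$F_4$ & $3x_2+6x_1+8$ & $2$ & $2,\ 3,\ 4$ & $2,\ -1,\ 2$\\
$E_6$ & $-x_3-1$ & $3$ & $9,\ 12$ & $0,\ -1$\\
$E_7$ & $-x_4-x_2+x_1-1$ & $4$ & $14,\ 18$ & $0,\ -1$\\
$E_8$ & $-x_5$ & $8$ & $15,\ 20,\ 30$ & $1,\ 0,\ -1$\\ \hline
\end{tabular}
\end{table}

\begin{proof}
By \eqref{central}, the rational number $q^aF(q)$ is an algebraic integer for infinitely many $q$. So $X^aF(X)$ is a polynomial. The characteristic polynomial of an elliptic element is palindromic, so $F(X)=F(X^{-1})$. Hence $F$ is a polynomial in $x_1$.

Let $2b$ be the largest eigenvalue of $h_{\CO_G}$ on $V$; the values of $b$ are in the table. By Theorem \ref{mainthm}, Proposition \ref{p:eigen} and \eqref{monotone}, we have $|F(q)|\le q^b\dim V$ for infinitely many $q$. So $F$ has degree at most $b$ in $x_1$.

Each listed $d$ is a regular number for $W$. Let $\omega$ be a primitive $d$-th root of unity. By \cite{Spr}, the multiplicity of $\omega$ as an eigenvalue of $y\in W$ is at most the multiplicity of $\Phi_d$ in the order polynomial of $G$. Equality holds for a single conjugacy class, that of the regular elements $y_d$ of order $d$.

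Since $\Phi_d$ does not divide the degree polynomial of $\chi$, formula \eqref{degree} shows that the denominator of \eqref{defF} has a pole of this maximal order at $\omega$. Hence $m(y_d)\ne0$, and comparison of the leading terms in \eqref{defF} gives
\[
F(\omega)=(\epsilon\eta)(y_d).
\]

We read $\eta$ from \cite[\S13.3]{Ca}.
\begin{itemize}
\item In type $G_2$, $\epsilon\eta$ is a linear character with value $-1$ on a Coxeter element $c$. We have $y_2=c^3$ and $y_3=c^2$.
\item In type $F_4$, $\epsilon\eta$ is a two-dimensional irreducible character of the quotient $S_3\times S_3$ of $W$, in which $c$ maps to a pair of $3$-cycles. We have $y_2=c^6$, $y_3=c^4$ and $y_4=c^3$.
\item In type $E$, $\epsilon\eta$ is the reflection character. The characteristic polynomials of the $y_d$ are $\Phi_9$ and $\Phi_3\Phi_{12}$ for $E_6$; $\Phi_2\Phi_{14}$ and $\Phi_2\Phi_{18}$ for $E_7$; and $\Phi_{15}$, $\Phi_{20}$, $\Phi_{30}$ for $E_8$.
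\end{itemize}
This gives the last column of the table.

We thus know $F$ at $2$, $3$, $5$, $6$ and $12$ distinct values of $x_1$ in the five types. In each case this number exceeds $b$, so $F$ is determined. The polynomials in the table take the required values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharpthm}]
Let $\pi$ be as in Proposition \ref{p:eigen}, put $\CO=\CO_\pi$, and let $V(j)$ be the $j$-eigenspace of $h_\CO$ on $V$. By Theorem \ref{decomp},
\[
F(q)=\sum_j\tr(c_1\mid V(j))\,q^{j/2},\qquad |\tr(c_1\mid V(j))|\le\dim V(j).
\]
We know that $\CO\le\CO_G$, and we compare leading terms for large $q$.

In types $E_7$ and $E_8$, $V$ is the adjoint representation, and $|F(q)|$ is asymptotic to $q^4$ and $q^5$ respectively. So $\theta(\CO)\ge4$ in type $E_7$ and $\theta(\CO)\ge5$ in type $E_8$. With Theorem \ref{mainthm}, this proves (2) and (3).

In type $G_2$ we have $F(q)\sim2q$, so $\dim V(2)\ge2$. Every orbit smaller than $G_2(a_1)$ has $\dim V(2)\le1$. Hence $\CO=G_2(a_1)$.

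In type $F_4$ we have $F(q)\sim3q^2$, so $\dim V(4)\ge3$. Every orbit smaller than $F_4(a_3)$ lies in the closure of $C_3(a_1)$, which has Jordan blocks $(5^2,4^2,3,2^2,1)$ on $V$. Such an orbit therefore has $\dim V(4)\le2$. Hence $\CO=F_4(a_3)$.

In type $E_6$ we have $F(q)\sim-q^3$, so $V(6)\ne0$, and $\CO$ is $A_3$, $A_3+A_1$ or $D_4(a_1)$. In the first two cases $H_\CO$ is connected, and $V(6)$ is a line in the Lie algebra of $L_\CO$. A maximal torus of $H_\CO$ acts trivially on this line, so $c_1$ does too. This would give $F(q)\sim+q^3$. Hence $\CO=D_4(a_1)$.
\end{proof}

\end{document}
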